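\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[textwidth=6in,textheight=9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gfour}{\gamma_4}
\newcommand{\gr}{\gamma_{\mathrm r}}
\newcommand{\ghr}{\gamma_{\mathrm{hr}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\para}[1]{\par\medskip\noindent{\bfseries\boldmath#1}\par\nobreak\smallskip\noindent\ignorespaces}
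\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Knots That Bound Smooth but No Ribbon M\"obius Bands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct knots in $S^3$ that bound smooth M\"obius bands in the standard $4$-ball but no ribbon M\"obius bands, and not even locally flat homotopy-ribbon ones. Thus the nonorientable slice--ribbon conjecture of Gilmer and Livingston fails already for the simplest nonorientable surface. Connected sums give, for every $h\ge1$, a knot whose nonorientable $4$-genus is at most $h$ and whose nonorientable ribbon genus is at least $9h/7$. The bands come from a dihedral action on a surface of genus $7$. The obstruction combines Casson--Gordon signature defects with the action of Dehn twists on the homology of a finite cover.
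\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a knot $K\subset S^3$, the \emph{nonorientable $4$-genus} $\gfour(K)$ is the minimum of $b_1(F)$ over smooth connected nonorientable surfaces $F\subset B^4$ with $\partial F=K$. As in \cite{GL}, we make no exception for slice knots, so $\gfour(K)=1$ means exactly that $K$ bounds a smooth M\"obius band. A smooth surface is \emph{ribbon} if the radius restricts to a Morse function on it with no interior local maxima. A locally flat surface $F$ is \emph{homotopy ribbon} if $\pi_1(S^3\setminus K)\to\pi_1(B^4\setminus F)$ is onto. Ribbon surfaces are homotopy ribbon. Taking the minimum over ribbon or over homotopy-ribbon nonorientable surfaces defines $\gr(K)$ and $\ghr(K)$, and
\[
\gfour(K)\le\gr(K),\qquad \ghr(K)\le\gr(K).
\]
Fox asked whether a knot that bounds a smooth disc must bound a ribbon disc \cite[Problem~25]{Fox}. Gilmer and Livingston stated the nonorientable counterpart as a conjecture: $\gr(K)=\gfour(K)$ for every $K$ \cite[Introduction]{GL}. We show that it fails for M\"obius bands.

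\begin{maintheorem}\label{mthm:mobius}
Infinitely many knots $K\subset S^3$ bound a smooth M\"obius band in $B^4$ but no homotopy-ribbon M\"obius band. For these knots
\[
\gfour(K)=1<\ghr(K)\le\gr(K).
\]
\end{maintheorem}

The M\"obius band is the surface next in complexity to the disc, and like a slice disc it has an exterior with $H_2=0$. Fox's question and its version for orientable surfaces of higher genus are listed as open in \cite[\S2.2.2]{DHJM}. We settle neither of them; see Remark~\ref{rem:disc}.

Under connected sum the difference between the genera grows linearly.

\begin{maintheorem}\label{mthm:linear}
For every $h\ge1$ there is a knot $K$ with $\gfour(K)\le h$ and $\gr(K)\ge\ghr(K)\ge9h/7$.
\end{maintheorem}

Upper bounds in the tabulations of Jabuka and Kelly \cite{JK}, D.~Lee and Sabloff \cite{LS} and S.-J.~Lee \cite{Lee} come from band moves. In \cite{Lee}, each smooth M\"obius band is given by a band move to a ribbon knot, and each of the further locally flat ones by a band move to a knot with Alexander polynomial one. Our examples show that searches of this kind cannot find every knot with $\gfour=1$, however many diagrams they examine.

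\begin{maintheorem}\label{mthm:bands}
Let $K$ be a knot of Theorem~\ref{mthm:mobius}. No band move takes $K$ to a ribbon knot or to a knot with Alexander polynomial one. However, $K$ is smoothly concordant to a knot that bounds a ribbon M\"obius band. In particular, neither $\gr$ nor $\ghr$ is a concordance invariant.
\end{maintheorem}

The double branched cover $Y$ of each of our knots is the union of two copies of a handlebody, glued by a free automorphism of order $3$ of a surface of genus $7$. It bounds a $4$-manifold $W$ with $b_2=1$, which we identify as the double cover of the standard $B^4$ branched along a M\"obius band. We arrange that a certain character $x\colon\pi_1(Y)\to\Z/3$ extends over $W$ only after $\Z/3$ is enlarged to $\Z/9$. Over the branched cover of a homotopy-ribbon band, on the other hand, we force $x$ to extend with values in $\Z/3$, and then to lift to an epimorphism onto the nonabelian group of order $21$. Because $\F_7$ has no primitive ninth root of unity, Dehn twists can make the signature defects of all such epimorphisms too large. No computer calculation is used, and we do not estimate the crossing numbers of the knots.

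The use of signature defects of finite covers as a ribbon obstruction is due to Casson and Gordon \cite{CG1,CG2}. Gilmer and Livingston applied it to show that $\gr$ is unbounded \cite[Thm.~C]{GL}, and related bounds appear in \cite{Friedl,AGL,GKS}. Livingston used metacyclic covers to count critical points of cobordisms \cite{Livingston}. Park and Powell observed that a ribbon obstruction might be nonzero on a slice knot when the boundary fails to carry the first homology of a cover \cite{PP}; our proof exploits a failure of this kind. The manifold $W$ is an order-three relative of the rational homology balls that Kawauchi built from involutions \cite{Kawauchi}; see \cite{AL,Simone} for other fillings that need $3$-handles. A triple cover of $W$ is assembled like the spine of a trisection \cite{GK}, and the action of Dehn twists that we use is a Prym representation in the sense of Looijenga \cite{Looijenga}, reduced modulo $7$.

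Section~\ref{sec:bounds} contains the restrictions on homotopy-ribbon surfaces. In Section~\ref{sec:construction} we build a family of smooth M\"obius bands, and in Section~\ref{sec:computations} we find a member of it with the required covers. The three theorems are proved in Section~\ref{sec:gap}.

\section{The bounds}\label{sec:bounds}

\subsection{Ranks of cohomology groups}\label{sec:ranks}

Let $Y$ be a rational homology $3$-sphere. A \emph{homotopy-ribbon filling} of $Y$ is a compact connected oriented topological $4$-manifold $X$ with $\partial X=Y$ such that $\pi_1(Y)\to\pi_1(X)$ is onto. For every local system $\cL$ on such an $X$, the restriction $H^1(X;\cL)\to H^1(Y;\cL)$ is injective, and $H^3(X;\cL)\cong H_1(X,Y;\cL)=0$. In particular $b_1(X)=b_3(X)=0$ and $\chi(X)=1+b_2(X)$.

\begin{lemma}\label{lem:cover}
If $K$ bounds a connected homotopy-ribbon surface $F$, then the double branched cover of $K$ has a homotopy-ribbon filling $X$ with $b_2(X)=b_1(F)$.
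\end{lemma}

\begin{proof}
The surface $F$ has a normal bundle \cite[\S9.3]{FQ}. Let $X$ be the double cover of $B^4$ branched along $F$. Surjectivity on $\pi_1$ passes to the double covers of the complements, and from these to the branched covers. Finally $\chi(X)=2-\chi(F)=1+b_1(F)$.
\end{proof}

Throughout, $Q=\F_7\rtimes\Z/3$ is the nonabelian group of order $21$, in which $1\in\Z/3$ acts as multiplication by $2$. We regard $\Z/3$ both as a quotient and as a subgroup of $Q$. For a connected space $Z$ and $\xi\in H^1(Z;\F_3)$, let $\cL_\xi$ be the local system with fibre $\F_7$ on which a loop $g$ acts by $2^{\xi(g)}$. The homomorphisms $\pi_1(Z)\to Q$ that lift $\xi$ correspond to the $1$-cocycles of $\pi_1(Z)$ with values in $\cL_\xi$. For $\xi\ne0$, such a homomorphism is onto exactly when its cohomology class is nonzero. In that case $H^1(Z;\cL_{\xi})$ and $H^1(Z;\cL_{-\xi})$ are the two nontrivial eigenspaces of the deck group on the first $\F_7$-cohomology of the triple cover defined by $\xi$.

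\begin{proposition}\label{prop:ranks}
Let $X$ be a homotopy-ribbon filling of $Y$, and put $b=b_2(X)$.
\begin{enumerate}
\item $\dim H^1(Y;\F_3)\le b+2\dim H^1(X;\F_3)$.
\item If $0\ne\xi\in H^1(X;\F_3)$, then
\[
\dim H^1(Y;\cL_\xi)\le b+1+\dim H^1(X;\cL_\xi)+\dim H^1(X;\cL_{-\xi}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cL$ be $\F_3$ or $\cL_\xi$, with dual $\cL^*$. The sequence $H^1(X;\cL)\to H^1(Y;\cL)\to H^2(X,Y;\cL)$ is exact. Its last term is dual to $H^2(X;\cL^*)$, which has dimension $\chi(X)-\dim H^0(X;\cL^*)+\dim H^1(X;\cL^*)$.
\end{proof}

\subsection{Signature defects}\label{sec:defects}

Let $Y$ be a closed oriented $3$-manifold with a principal bundle $\psi$ for a finite group $H$. When $Y$ is connected we specify $\psi$ by a homomorphism $\pi_1(Y)\to H$. Some number $r\ge1$ of copies of this bundle bound a principal bundle $\wt Z\to Z$ over a compact oriented $4$-manifold, and the \emph{signature defect} is
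\[
\rho(Y,\psi)=\frac1r\Bigl(\frac{\sign\wt Z}{|H|}-\sign Z\Bigr).
\]
Any topological $Z$ gives the same value, by Novikov additivity and the multiplicativity of the signature in finite covers of closed topological manifolds \cite{Schafer}. The defect is additive under disjoint unions and connected sums, and does not change when $H$ is replaced by the image of $\psi$. The next bound is the argument of Casson and Gordon \cite{CG2}.

\begin{proposition}\label{prop:defect}
Let $X$ be a homotopy-ribbon filling of $Y$, and suppose that $\pi_1(Y)$ is generated by $g$ elements. If $\psi\colon\pi_1(Y)\to Q$ extends over $X$, then $|\rho(Y,\psi)|\le2b_2(X)+g$.
\end{proposition}

\begin{proof}
Let $\wt X$ be the connected cover given by the kernel of the extension, and let $n$ be its degree. Then $b_1(\wt X)\le n(g-1)+1$ and $b_3(\wt X)=0$. Hence
\[
b_2(\wt X)=n\chi(X)-1+b_1(\wt X)\le n\bigl(b_2(X)+g\bigr).
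\]
Now bound each signature by the corresponding second Betti number.
\end{proof}

For an element $a\in Q$ of order $k$, put
\[
\Phi(a)=\tfrac13\bigl(1-k^{-2}\bigr).
\]
Thus $\Phi(\psi(\ell))$ is defined for any unoriented closed curve $\ell$.

\begin{lemma}\label{lem:surgery}
Let $\ell\subset Y$ be a framed knot, $\psi\colon\pi_1(Y)\to Q$ a homomorphism, $n$ a positive multiple of $21$, and $\varepsilon=\pm1$. Let $Y'$ be the result of $\varepsilon/n$-surgery on $\ell$, and let $\psi'$ agree with $\psi$ on the exterior of $\ell$. Then, for a universal sign $\varepsilon_0$,
\[
\bigl|\rho(Y',\psi')-\rho(Y,\psi)-\varepsilon_0\varepsilon\, n\,\Phi(\psi(\ell))\bigr|\le3 .
\]
\end{lemma}

\begin{proof}
The homomorphism $\psi'$ exists because $\psi(\ell)^n=1$. Let $T$ and $T'$ be the old and the new solid torus. Then $Y''=T'\cup-T$ is the lens space $L(n,1)$, with an orientation that changes with $\varepsilon$. Glue $Y\times[0,1]$ to $Y''\times[0,1]$ along $T\times\{1\}$. This is a cobordism from $Y\sqcup Y''$ to $Y'$ with one $1$-handle and one $2$-handle, and the $Q$-bundles extend over it. Its signature and that of its $Q$-cover are at most $1$ and $|Q|$ in absolute value. So the defect of $Y'$ is within $2$ of the sum of the defects of $Y$ and $Y''$.

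Let $k$ be the order of $\psi(\ell)$. For $0<j<k$, the character of $\pi_1(L(n,1))$ that sends the core of $T$ to $e^{2\pi ij/k}$ has Casson--Gordon invariant $\pm\bigl(2nj(k-j)/k^2-1\bigr)$, the sign depending only on the orientation \cite[Lemma~3.1]{CG1}. The defect of $Y''$ is $1/k$ times the sum of these numbers, namely $\pm\bigl(n\Phi(\psi(\ell))-1+1/k\bigr)$.
\end{proof}

\section{M\"obius bands built from a dihedral action}\label{sec:construction}

\subsection{The surfaces}\label{sec:surfaces}

Let $G=\langle\phi,s\mid\phi^3,s^2,(s\phi)^2\rangle$. Cut off the corners of a hexagon with edge word $a_1a_1a_2a_2a_3a_3$ to obtain a $12$-gon $D$. Identifying the edges in pairs gives a disc with three crosscaps, which we call $A$. The edges become disjoint arcs $\alpha_1,\alpha_2,\alpha_3\subset A$, and the six other sides of $D$ form $\partial A$. Regard $A$ as an orbifold with mirror boundary. Its group is
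\[
\langle a_1,a_2,a_3,\mu\mid\mu^2,\ [\mu,a_1^2a_2^2a_3^2]\rangle ,
\]
and we map it onto $G$ by
\[
\mu\mapsto s,\qquad a_1,a_2\mapsto s\phi,\qquad a_3\mapsto s\phi^{-1}.
\]
All four generators reverse orientation and are sent to reflections. So the corresponding cover is a closed connected oriented surface $\Sigma$ with $\chi(\Sigma)=-12$, that is, of genus $7$. The element $\phi$ acts freely on $\Sigma$ and preserves orientation. Each of the three reflections reverses orientation and fixes one circle, which maps homeomorphically to $\partial A$. Put
\[
c=\Fix(s),\qquad \Sigma'=\Sigma/\langle\phi\rangle,\qquad S=\Sigma/\langle s\rangle .
\]
Then $\Sigma'$ is closed of genus $3$, while $S$ has $\chi(S)=-6$ and $\partial S=c$. Let $\beta_i\subset S$ be the preimage of $\alpha_i$.

\begin{lemma}\label{lem:P}
Each $\beta_i$ is a single properly embedded arc. A regular neighbourhood of $c\cup\beta_1\cup\beta_2\cup\beta_3$ in $S$ is homeomorphic to $A$ minus an open disc, with $\beta_i$ corresponding to $\alpha_i$. Its closed complement $P$ is a disc with four crosscaps.
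\end{lemma}

\begin{proof}
The reflections in the six mirror sides of $D$ are the conjugates of $\mu$ by the initial subwords of $a_1^2a_2^2a_3^2$. So $D$ has a lift $D_0$ whose mirror sides are fixed, in cyclic order, by
\[
s,\quad s\phi^{-1},\quad s,\quad s\phi^{-1},\quad s,\quad s\phi .
\]
Consecutive reflections in this list generate $G$. Hence the preimage of $\alpha_i$ in $\Sigma$ is one circle, and $\beta_i$ is an arc. The map $S\to A$ is a homeomorphism on the boundary and takes the two sides of $\beta_i$ to the two sides of $\alpha_i$. This identifies the regular neighbourhoods. It follows that $P$ is connected, has one boundary circle, and has $\chi(P)=-3$.

Cut $\Sigma$ along the preimages of the $\alpha_i$. The result is the union of the polygons $gD_0$, $g\in G$. All three reflections occur in the list above, so for each reflection $r$ the polygons $gD_0$ and $rgD_0$ share a side in $\Fix(r)$. Since $s\phi$ and $s\phi^{-1}$ generate $G$, the union remains connected when $c$ is removed. So the orientation cover of $P$ is connected.
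\end{proof}

We write $\wt P\subset\Sigma$ for the preimage of $P$. Let $e_1,\dots,e_4$ be the cores of the crosscaps of $P$, oriented so that $[\partial P]=2e_0$, where $e_0=e_1+\dots+e_4$. Let $d_1,d_2,d_3\subset S\setminus P$ be the cores of the three other crosscaps; in the picture of $D$, the curve $d_i$ cuts off the corner between the two edges labelled $a_i$, and $P$ lies in the middle. The seven cores form a basis of $H_1(S;\Z)$.

An \emph{admissible system} $m=(m_1,m_2,m_3)$ consists of three disjoint two-sided simple closed curves in the interior of $S$ such that $m_i$ crosses $\beta_i$ exactly once and misses the other two arcs. One admissible system, with $[m_i]=d_i\pm e_i$, is obtained by pushing a finger of $d_i$ through the $i$th crosscap of $P$. Every diffeomorphism of $S$ supported in $P$ takes admissible systems to admissible systems. This freedom is the only way in which we shall vary the knots.

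\subsection{The four-ball}\label{sec:ball}

Fix an admissible system $m$. Attach $2$-handles to $S\times[0,1]$ along the curves $m_i\times\{1\}$, and call the resulting $3$-manifold $M$. Write $\partial M=S\cup_cF_0$, where $S=S\times\{0\}$. The halves of $\beta_i$ join both sides of $m_i$ to $c$, so $F_0$ is connected. It has one boundary circle and Euler characteristic $0$, and is therefore a M\"obius band. The $2$-handles cancel the $1$-handles with cocores $\beta_i\times[0,1]$, so $P\subset M$ is a homotopy equivalence.

In the orientation cover $\wt M$, identify the two preimages of each point of $F_0$. This gives an oriented $3$-manifold $N$ with $\partial N=\Sigma$. The involution $s$ extends over $N$, with fixed set $F_0$ and quotient $M$. The manifold $N$ is a handlebody: it consists of a collar of $\Sigma$, six $2$-handles along the lifts of the $m_i$, and a solid torus, the twisted interval bundle over a M\"obius band.

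Let $G$ act on the unit disc $D^2\subset\mathbb C$, with $\phi$ acting as rotation through $2\pi/3$ and $s$ as complex conjugation. Let $J\subset\partial D^2$ be a short $s$-invariant arc containing $1$. Using the diagonal action, define
\[
V=(\Sigma\times D^2)/\langle\phi\rangle,\qquad W=V\cup_{\Sigma\times J}(N\times J).
\]
After corners are smoothed, $W$ is a smooth oriented $4$-manifold, and the diagonal action of $s$ on the two pieces is a smooth involution $\tau$ of $W$. The three reflections are conjugate under $\langle\phi\rangle$ and have disjoint fixed circles in $\Sigma$. So the fixed set of $\tau$ is the M\"obius band
\[
F=\bigl(c\times[-1,1]\bigr)\cup\bigl(F_0\times\{1\}\bigr),\qquad\partial F=c\times\{-1\}.
\]
Thus $W$ is the double cover of the smooth manifold $W/\tau$ branched along a smooth properly embedded M\"obius band.

\begin{proposition}\label{prop:ball}
For every admissible system, $W/\tau$ is diffeomorphic to $B^4$.
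\end{proposition}

\begin{proof}
Consider the projection $V/\tau=(\Sigma\times D^2)/G\to A$. Outside a collar of $\partial A$ it is a disc bundle. The part over the collar is
\[
c\times\bigl(([-1,1]\times D^2)/(t,z)\sim(-t,\bar z)\bigr).
\]
The second factor is a $3$-ball, attached to the fibre of the disc bundle along the disc $\{1\}\times D^2$ in its boundary. We absorb these balls into the disc bundle by a diffeomorphism that preserves the coordinate in $c$. Hence $V/\tau$ has one $0$-handle and three $1$-handles, whose cocores are the preimages of the $\alpha_i$. Its boundary contains $S=(\Sigma\times\{1\})/s$, which meets the $i$th belt sphere transversely in $\beta_i$.

Next consider $(N\times J)/\tau\to M$. Outside a collar of $F_0$ it is an interval bundle. The part over the collar is a bundle over $F_0$ whose fibre is the disc $([-1,1]\times J)/\pm1$, attached along the arc $\{1\}\times J$ in its boundary. We absorb these discs as well; over $\partial F_0$ this only shrinks the region attached to $V/\tau$. Therefore $W/\tau$ is obtained from $V/\tau$ by attaching an interval bundle over $M$ along its restriction to $S$. The part of this bundle over $S\times[0,1]$ is an external collar. The part over each $2$-handle of $M$ is a $4$-dimensional $2$-handle with attaching circle $m_i$.

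By admissibility, $m_i$ crosses the $i$th belt sphere once and misses the others. So the three pairs of handles cancel, whatever the framings.
\end{proof}

We have obtained a knot $K_m=\partial F\subset S^3$ with $\gfour(K_m)=1$. Its double branched cover is $Y_m=\partial W$.

\subsection{The double branched cover}\label{sec:branched}

The boundary of $V$ is a mapping torus of $\phi$. Removing $\Sigma\times J$ from it leaves a product, so $Y_m$ has a Heegaard splitting
\begin{equation}\label{eq:heegaard}
Y_m=N\cup_\Sigma(-N),
\end{equation}
in which the first handlebody is attached to $\Sigma$ by the identity and the second by $\phi$. In particular $\pi_1(Y_m)$ is generated by $7$ elements. We identify the homomorphisms on $\pi_1(Y_m)$ with those homomorphisms $\psi$ on $\pi_1(\Sigma)$ for which both $\psi$ and $\psi\circ\phi$ extend over $N$. The involution $\tau$ preserves the Heegaard surface $\Sigma\times\{e^{\pi i/3}\}$ and acts on it by $\phi s$.

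For an odd prime $p$ and $z\in H^1(\Sigma;\F_p)$, write $z=z_++z_-$ with $z_\pm\circ s=\pm z_\pm$. If $z$ extends over $N$, then so do $z_+$ and $z_-$.

\begin{lemma}\label{lem:branched}
Let $p$ be an odd prime.
\begin{enumerate}
\item The inclusion $\wt P\subset N$ induces an isomorphism on $\F_p$-homology. The same holds for the preimage of $\wt P$ in any regular cover of $N$ of odd degree.
\item Every $z\in H^1(Y_m;\F_p)$ satisfies $z\circ\phi=-z\circ s$. If $z_-=0$, then $z=0$.
\item $\dim H^1(Y_m;\F_p)\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The inclusion $\wt P\subset\wt M$ is a homotopy equivalence. Up to homotopy, $N$ is obtained from $\wt M$ by attaching the mapping cylinder of a double covering of circles. In a regular cover of odd degree this cylinder lifts to cylinders of the same kind, and attaching them does not change $\F_p$-homology.

(b) Since $Y_m/\tau=S^3$, the involution $\tau$ acts as $-1$ on $H^1(Y_m;\F_p)$. This is the first assertion. If $z_-=0$, then $z\circ\phi=-z$, and $\phi^3=1$ gives $z=0$.

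(c) By (b), the map $z\mapsto z_-$ embeds $H^1(Y_m;\F_p)$ in the $(-1)$-eigenspace of $s$ on $H^1(N;\F_p)$. That space has dimension $7-\dim H^1(M;\F_p)=3$.
\end{proof}

\section{Computations}\label{sec:computations}

A two-sided simple closed curve $\gamma\subset P$ has two lifts $\gamma^+$ and $\gamma^-=s\gamma^+$ in $\Sigma$. The Dehn twist $T_\gamma$, for one of its two directions, lifts to $T_{\gamma^+}T_{\gamma^-}^{-1}$. For $\psi\colon\pi_1(\Sigma)\to Q$ define
\begin{equation}\label{eq:slope}
\Delta_\gamma(\psi)=\Phi(\psi(\gamma^+))-\Phi(\psi(\gamma^-))-\Phi(\psi(\phi\gamma^+))+\Phi(\psi(\phi\gamma^-)).
\end{equation}
In Section~\ref{sec:gap} this number will be the rate at which twisting along $\gamma$ changes the signature defect. We call $\psi$ \emph{balanced} if $\Delta_\gamma(\psi)=0$ for every two-sided simple closed curve $\gamma\subset P$. This section proves the following.

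\begin{proposition}\label{prop:system}
There are an admissible system $m$ and a nonzero class $x\in H^1(Y_m;\F_3)$ such that:
\begin{enumerate}
\item $\dim H^1(Y_m;\F_3)=3$;
\item $\dim H^1(Y_m;\cL_{x})=\dim H^1(Y_m;\cL_{-x})\ge3$;
\item every balanced homomorphism $\pi_1(Y_m)\to\Z/3$ is a multiple of $x$;
\item no epimorphism $\pi_1(Y_m)\to Q$ that lifts $x$ or $-x$ is balanced.
\end{enumerate}
\end{proposition}

\subsection{Homology modulo three}\label{sec:three}

Let $\Lambda=H_1(\Sigma;\F_3)$, with intersection pairing $a\cdot b$. The eigenspaces $\Lambda^+$ and $\Lambda^-$ of $s$ are complementary Lagrangians of dimension $7$. We identify $\Lambda^+$ with $H_1(S;\F_3)$ by projection. It is the sum of the two $4$-dimensional subspaces
\[
E=\langle e_1,e_2,e_3,e_4\rangle,\qquad C=\langle d_1,d_2,d_3,e_0\rangle ,
\]
which are carried by $P$ and by its complement. For an admissible system $m$, the kernel $L$ of $\Lambda\to H_1(N;\F_3)$ is an $s$-invariant Lagrangian. Thus $L=L^+\oplus L^-$, where
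\[
L^+=\langle m_1,m_2,m_3\rangle,\qquad L^-=\Lambda^-\cap(L^+)^\perp .
\]

\begin{lemma}\label{lem:realize}
Every automorphism of $E$ that fixes $e_0$ is induced by a diffeomorphism supported in $P$. Every subspace of $\Lambda^+$ complementary to both $E$ and $C$ equals $L^+$ for some admissible system.
\end{lemma}

\begin{proof}
Let $y_{ij}$ be Lickorish's diffeomorphism \cite{Lickorish} that slides crosscap $i$ through crosscap $j$. It is supported in a one-holed Klein bottle with boundary class $2(e_i+e_j)$, and it reverses $e_i$. So it acts by $e_i\mapsto-e_i$ and $e_j\mapsto e_j+2e_i$, and fixes the other cores. For distinct $i,j\le3$, the maps $y_{i4}$ and $y_{ij}y_{i4}$ preserve $\langle e_1,e_2,e_3\rangle$ and act on it as a sign change and an elementary matrix. They generate the group $GL_3(\F_3)$ of automorphisms that fix $e_0$ and preserve this subspace. This group is maximal in the stabilizer $\F_3^3\rtimes GL_3(\F_3)$ of $e_0$, and it does not contain $y_{41}$. This proves the first assertion.

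A complement of $E$ has a basis $d_i+\eta_i$ with $\eta_i\in E$. It is complementary to $C$ exactly when $\eta_1,\eta_2,\eta_3,e_0$ is a basis of $E$. In that case apply to the system with classes $d_i\pm e_i$ a diffeomorphism that sends $\pm e_i$ to $\eta_i$ for $i\le3$.
\end{proof}

\para{A symmetric form.}
Put $\theta=\phi-\phi^{-1}$ on $\Lambda$. It exchanges $\Lambda^+$ and $\Lambda^-$ and satisfies $\theta a\cdot b=-a\cdot\theta b$. Over $\F_3$ we have
\begin{equation}\label{eq:theta}
\theta^3=0,\qquad\phi(1-\theta)=1+\theta,\qquad\ker\theta=\ker(\phi-1).
\end{equation}
So $q(a,b)=\theta a\cdot b$ is a symmetric form on $\Lambda^+$, and its radical is $R=\Lambda^+\cap\ker\theta$. Let $\pi\colon\Sigma\to\Sigma'$ be the projection and $\pi^!$ the transfer in homology. Note that $\pi_*\pi^!=3=0$. A class in $H_1(S;\F_3)$ dies in $H_1(A;\F_3)$ exactly when it has zero intersection with each $\beta_i$, so $E=\Lambda^+\cap\ker\pi_*$.

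\begin{lemma}\label{lem:form}
We have $\dim R=3$ and $\dim(R\cap E)=2$, and $q$ vanishes on $E\times E$.
\end{lemma}

\begin{proof}
The class in $H^1(\Sigma';\F_3)$ that defines $\pi$ is dual to a nonseparating simple closed curve $b$. This cohomology class is anti-invariant under $s$, because $s\phi s=\phi^{-1}$; so $[b]$ is invariant. Write $\Sigma'$ as the connected sum of a torus containing $b$ and a surface of genus $2$. Then $\Sigma$ is the connected sum of a torus, on which $\phi$ is a translation, and three surfaces of genus $2$, which $\phi$ permutes. Hence $\Lambda\cong\F_3^2\oplus\F_3[\Z/3]^4$, and
\[
\ker\pi^!=\langle b\rangle,\qquad\ker\theta=\im\pi^!\oplus\langle\tilde b\rangle ,
\]
where $\tilde b$ is a lift of $b$. Both eigenspaces of $s$ on $H_1(\Sigma';\F_3)$ have dimension $3$. So $\im\pi^!$ meets $\Lambda^+$ and $\Lambda^-$ in dimensions $2$ and $3$, and $\pi_*$ maps $\ker\theta/\im\pi^!$ isomorphically to the invariant line $\langle b\rangle$. This gives the two dimensions in the statement, and also $\dim(\Lambda^-\cap\ker\theta)=3$.

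Consequently $\theta\Lambda^-$ has dimension $4$. It lies in $E$ because $\pi_*\theta=0$, so it equals $E$. Finally $q(\theta a,\theta a')=-\theta^3a\cdot a'=0$.
\end{proof}

\para{The first choice of $m$.}
The form $q$ is nondegenerate on the $4$-dimensional space $\Lambda^+/R$, and the image $\overline E$ of $E$ is a totally isotropic plane. The totally isotropic planes complementary to $\overline E$ are the three other members of its ruling, and they are pairwise complementary. The image of $C$ contains a plane $\Pi$ complementary to $\overline E$. If $\Pi$ met all three planes nontrivially, it would contain three isotropic lines. It would then be totally isotropic, hence one of the three, and so complementary to the other two. Thus one of the three planes is complementary to $\Pi$.

Its preimage $T\subset\Lambda^+$ is a $5$-dimensional totally isotropic subspace with $R\subset T$ and $T+E=T+C=\Lambda^+$. The planes $T\cap E$ and $T\cap C$ have a common complement in $T$, as do any two subspaces of equal dimension. By Lemma~\ref{lem:realize} we may choose $m$ so that $L^+$ is this complement.

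Since $q$ vanishes on $L^+$, we have $\theta L^+\subset L^-$. By \eqref{eq:theta}, the $3$-dimensional space $(1+\theta)L^+=\phi(1-\theta)L^+$ lies in $L\cap\phi L$. The dimension of $H_1(Y_m;\F_3)=\Lambda/(L+\phi L)$ equals that of $L\cap\phi L$. With Lemma~\ref{lem:branched}(c), this gives Proposition~\ref{prop:system}(a).

\para{The class $x$.}
The subspaces $L^+$ and $R$ of $T$ meet nontrivially, by dimension. Since $L^+\cap E=0$ and $R\cap E$ has codimension one in $R$, their intersection is a line. Let $\lambda$ span it, and define $x\in H^1(\Sigma;\F_3)$ by $x(a)=a\cdot\lambda$. By Poincar\'e duality, the multiples of $x$ are exactly the classes $z$ with
\begin{equation}\label{eq:x}
z(L)=0,\qquad z\circ\phi=z,\qquad z\circ s=-z .
\end{equation}
In particular $x\in H^1(Y_m;\F_3)$. Since $\lambda\notin E$, we have $\pi_*\lambda\ne0$, so $\lambda$ is not a transfer. Equivalently,
\begin{equation}\label{eq:notpullback}
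x\notin\pi^*H^1(\Sigma';\F_3).
\end{equation}

We also need to describe $x$ on $\wt P$. By duality, every anti-invariant class in $H^1(\wt P;\F_3)$ is given by intersection with the transfer of a class $\sum c_je_j\in E$, which is unique modulo $e_0$. We call $c_1,\dots,c_4$ its \emph{labels}. The restriction of $x$ to $\wt P$ is nonzero by Lemma~\ref{lem:branched}(a). By Lemma~\ref{lem:realize}, its labels are $0,0,1,1$ for a suitable system of crosscaps of $P$. Hence an arc divides $P$ into two one-holed Klein bottles $P_1$ and $P_2$ such that $x$ vanishes on each of their preimages $\wt P_1$ and $\wt P_2$.

\subsection{Homology modulo seven}\label{sec:seven}

Let $\wh\Sigma\subset\wh N$ be the triple covers of $\Sigma\subset N$ defined by $x$, and let $\wh P$ be the preimage of $\wt P$. Since $x$ is $\phi$-invariant, $\wh\Sigma\to\Sigma'$ is a regular cover of degree $9$. Its group is cyclic, for otherwise $x$ would extend to a homomorphism on that group, contrary to \eqref{eq:notpullback}. So a lift $\hat\phi$ of $\phi$ has order $9$, and $t=\hat\phi^3$ generates the deck group over $\Sigma$. The involution $s$ has fixed points and preserves $\ker x$, so it lifts to an involution $\hat s$ of $\wh N$. An automorphism of $\Z/9$ of order $2$ is inversion, so $\hat s\hat\phi\hat s=\hat\phi^{-1}$ on $\wh\Sigma$.

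Let $\omega$ be either of the primitive cube roots of unity in $\F_7$, and put
\[
U=\ker(t-\omega)\subset H_1(\wh\Sigma;\F_7),\qquad (a,b)=a\cdot\hat sb\quad(a,b\in U).
\]
Then $\dim U=-\chi(\Sigma)=12$. The map $\hat s$ reverses orientation and carries $U$ to the $\omega^{-1}$-eigenspace, which is dual to $U$ under the intersection pairing. So $(\ ,\ )$ is a nondegenerate symmetric form, and $\hat\phi$ is self-adjoint for it. The cubes in $\F_7^\times$ are $\pm1$, so
\begin{equation}\label{eq:field}
\K=\F_7[\hat\phi]/(\hat\phi^3-\omega)\quad\text{is a field with $343$ elements,}
\end{equation}
and $U$ is a $4$-dimensional vector space over $\K$.

Let $\wh L$ be the kernel of $U\to H_1(\wh N;\F_7)$. It is totally isotropic, because $\hat s$ extends over $\wh N$, and it has dimension $6$. Let $U_P$ be the $\omega$-eigenspace of $H_1(\wh P;\F_7)$. By Lemma~\ref{lem:branched}(a), it embeds in $U$ and
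\begin{equation}\label{eq:split}
U=\wh L\oplus U_P .
\end{equation}
Put $U_0=U_P\cap U_P^\perp$ and $\overline U=U_P/U_0$. Let $\cO$ be the group of isometries of $U$ that fix $U_P^\perp$ pointwise. It acts on $\overline U$.

\para{Dehn twists.}
Call a two-sided simple closed curve $\gamma\subset P$ \emph{liftable} if $x(\gamma^+)=0$. Choose a lift $g\subset\wh\Sigma$ of $\gamma^+$, and let $[\gamma^+]$ and $[\gamma^-]$ be the components in $U$ of the classes of $g$ and $\hat sg$. Other choices change these vectors only by nonzero scalars. They span a totally isotropic subspace of $U_P$, because the six lifts of $\gamma$ are disjoint. The twist $T_\gamma$ lifts to the product of the twists along the curves $t^jg$ and the inverse twists along the curves $t^j\hat sg$. For $a\in U$ we have $\sum_j(a\cdot t^jg)\,t^jg=3(a,[\gamma^-])[\gamma^+]$, and similarly for $\hat sg$. So the lift acts on $U$ by
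\begin{equation}\label{eq:twist}
a\longmapsto a\pm3\bigl((a,[\gamma^-])[\gamma^+]-(a,[\gamma^+])[\gamma^-]\bigr).
\end{equation}
For a totally isotropic plane $\langle v,w\rangle$, let $\Xi(v,w)$ be the group of the seven isometries $a\mapsto a+k\bigl((a,w)v-(a,v)w\bigr)$, $k\in\F_7$. It depends only on the plane.

Let $\Gamma$ be the group generated by the cubes $T_\gamma^3$ for all liftable $\gamma$. Its elements act trivially on $\Lambda$. Their lifts supported in $\wh P$ act on $U$ through a subgroup $\cE\subset\cO$. By \eqref{eq:twist}, $\cE$ contains $\Xi([\gamma^+],[\gamma^-])$ whenever these two vectors are independent.

We recall some facts about a split $4$-dimensional quadratic space over $\F_7$ \cite[Ch.~11 and~12]{Taylor}. It can be written as $\F_7^2\otimes\F_7^2$, with the pure tensors as its isotropic vectors. The common kernel $\Omega$ of the determinant and the spinor norm is the image of $SL_2(\F_7)\times SL_2(\F_7)$, and has index $4$ in the orthogonal group. The totally isotropic planes form two rulings. The groups $\Xi$ of two distinct planes in one ruling generate the corresponding factor $SL_2(\F_7)$.

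\begin{lemma}\label{lem:twists}
The space $U_0$ has dimension $2$, and $\overline U$ is split of dimension $4$. Moreover:
\begin{enumerate}
\item $\cE$ contains every element of $\cO$ that acts on $\overline U$ by an element of $\Omega$, and all elements of $\Omega$ arise in this way;
\item every linear map $\overline U\to U_0$ is induced by $g-1$ for some $g\in\cE$;
\item there is a liftable curve $\gamma_0$ for which $[\gamma_0^+]$ and $[\gamma_0^-]$ are independent modulo $U_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $\wt P$ is the union of the two-holed tori $\wt P_1$ and $\wt P_2$ along two arcs. The class $x$ vanishes on both tori but not on their union. Each $\wt P_i$ has three lifts, and we identify it with the lift preserved by $\hat s$. By the Mayer--Vietoris sequence, taking components in $U$ gives an orthogonal decomposition
\[
U_P\cong H_1(\wt P_1;\F_7)\oplus H_1(\wt P_2;\F_7),
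\]
and the form on each summand is $\frac13\,a\cdot sb$.

In $P_i$ consider three two-sided curves: a curve parallel to $\partial P_i$, the boundary of a crosscap, and a curve that passes once through both crosscaps. Lifts of these curves give a basis $r_i,u_i,v_i$ of $H_1(\wt P_i;\F_7)$, with
\[
sr_i=r_i,\qquad su_i=u_i,\qquad sv_i=-v_i\pm r_i,\qquad u_i\cdot v_i=\pm1 .
\]
Therefore $U_0=\langle r_1,r_2\rangle$, and $\overline U$ is the sum of the hyperbolic planes $\langle u_1,v_1\rangle$ and $\langle u_2,v_2\rangle$, with $u_i$ and $v_i$ isotropic.

Choose one of the three curves in $P_1$ and one in $P_2$. Let $\gamma$ be their band sum along a band that crosses the dividing arc once. It is liftable. A lift of $\gamma^+$ has class $t^jw_1+t^kw_2$, where $w_i\in H_1(\wt P_i;\F_7)$ is the class of a lift of the chosen curve. Here $j\not\equiv k\pmod3$. Otherwise the two $\hat s$-invariant lifts of $\wt P_1$ and $\wt P_2$ would be adjacent along one arc, hence along both, and $x$ would vanish on $\wt P$. We obtain
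\[
[\gamma^+]=\omega^jw_1+\omega^kw_2,\qquad[\gamma^-]=\omega^{-j}sw_1+\omega^{-k}sw_2 .
\]
Now $sw_i\equiv\pm w_i$ modulo $U_0$, and $\omega^{j-k}\ne\pm\omega^{k-j}$. So $[\gamma^+]$ and $[\gamma^-]$ span $\langle w_1,w_2\rangle$ modulo $U_0$. If neither chosen curve is of the third kind, they span exactly $\langle w_1,w_2\rangle$. The choice $(u_1,u_2)$ proves (c).

The choices $(u_1,u_2)$, $(v_1,v_2)$, $(u_1,v_2)$ and $(v_1,u_2)$ give two planes in each ruling of $\overline U$. So the image of $\cE$ contains $\Omega$. Let $\mathcal N\subset\cO$ be the subgroup that acts trivially on $\overline U$. The map $g\mapsto(g-1)|_{U_P}$ is a homomorphism $\mathcal N\to\Hom(\overline U,U_0)$. Its kernel consists of the isometries that fix $U_P+U_P^\perp=U_0^\perp$ pointwise. These form the group $\Xi(r_1,r_2)$, which lies in $\cE$. The subgroups $\Xi(r_1,u_2)$ and $\Xi(u_1,r_2)$ of $\cE\cap\mathcal N$ give the maps $a\mapsto(a,u_2)r_1$ and $a\mapsto(a,u_1)r_2$. Their conjugates under $\cE$ span $\Hom(\overline U,U_0)$, because the $\Omega$-orbit of $u_i$ spans $\overline U$. This proves (b) and shows that $\mathcal N\subset\cE$, from which (a) follows.
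\end{proof}

\para{The second choice of $m$.}
We next move $\wh L$ so that it contains a $\hat\phi$-invariant subspace.

\begin{lemma}\label{lem:line}
There are a $1$-dimensional $\K$-subspace $I\subset U$ and $g\in\cE$ with $I\subset g\wh L$.
\end{lemma}

\begin{proof}
Since $\hat\phi$ is self-adjoint, $(\ ,\ )$ is the trace of a nondegenerate symmetric $\K$-bilinear form on $U$. The isotropic $\K$-lines of this form are the points of a smooth quadric surface over $\K$, so there are at least $343^2+1=117650$ of them. Each of the spaces $U_P$ and $U_P^\perp$ meets at most $(7^6-1)/6=19608$ of these lines nontrivially. For each of the eight $\F_7$-lines in $U_0$, the isotropic $\K$-lines orthogonal to it form a plane section of the quadric, which has at most $2\cdot343+1=687$ points. As $2\cdot19608+8\cdot687<117650$, there is a $\K$-line $I$, totally isotropic for $(\ ,\ )$, with
\[
I\cap U_P=I\cap U_P^\perp=I^\perp\cap U_0=0 .
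\]

Let $\sigma\colon I\to\wh L$ be the projection along $U_P$. It is injective, and $\wh L\cap U_P^\perp=0$ by \eqref{eq:split}. The map $\sigma\oplus\mathrm{id}\colon I\oplus U_P^\perp\to\sigma(I)\oplus U_P^\perp$ is an isometry, since $I$ and $\sigma(I)$ are totally isotropic and $\sigma(a)-a\in U_P$. By Witt's extension theorem it extends to an element $g'\in\cO$, and $g'I\subset\wh L$.

The space $U_P\cap I^\perp$ has dimension at least $3$ and embeds in $\overline U$. So it contains a nondegenerate plane, and hence vectors of nonzero square norm and of nonsquare norm. The reflections in these vectors belong to $\cO$ and fix $I$ pointwise. Their products realize all four values of the determinant and spinor norm on $\overline U$. After composing $g'$ on the right with such a product, we have $g'\in\cE$ by Lemma~\ref{lem:twists}(a). Take $g=g'^{-1}$.
\end{proof}

Replace $m$ by its image under an element of $\Gamma$ that induces $g$. This is our final system. The replacement does not change $L$, so everything in \S\ref{sec:three} remains true with the same $x$. It changes $\wh L$ to $g\wh L$, and \eqref{eq:split} holds for the new system as well. We now have $I=\hat\phi I\subset\wh L\cap\hat\phi\wh L$.

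The triple cover of $Y_m$ defined by $x$ is the union of two copies of $\wh N$ glued by $\hat\phi$. The $\omega$-eigenspace of its first $\F_7$-homology is $U/(\wh L+\hat\phi\wh L)$, of dimension $\dim(\wh L\cap\hat\phi\wh L)\ge3$. So one of the groups $H^1(Y_m;\cL_{\pm x})$ has dimension at least $3$. They are isomorphic because $\tau^*x=-x$. This proves Proposition~\ref{prop:system}(b).

\subsection{Balanced homomorphisms}\label{sec:balanced}

\begin{proof}[Proof of Proposition~\ref{prop:system}(c)]
Let $z\in H^1(Y_m;\F_3)$ be nonzero. By Lemma~\ref{lem:branched}(b), $z\circ\phi=-z\circ s$ and $z_-\ne0$. If $z_+=0$, then $z$ satisfies \eqref{eq:x} and is a multiple of $x$. Suppose that $z_+\ne0$; we show that $z$ is not balanced. We have
\[
\Delta_\gamma(z)=2\Phi(z(\gamma^+))-2\Phi(z(\gamma^-)),\qquad z(\gamma^\pm)=z_+(\gamma^+)\pm z_-(\gamma^+).
\]
If two elements of $\F_3$ are nonzero, then exactly one of their sum and their difference is zero. So it suffices to find $\gamma$ with $z_+(\gamma^+)\ne0$ and $z_-(\gamma^+)\ne0$.

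By Lemma~\ref{lem:branched}(a), both $z_+$ and $z_-$ are nonzero on $\wt P$. Thus $z_+$ comes from a nonzero functional $\zeta$ on $E$, and the labels $c_1,\dots,c_4$ of $z_-$ are not all equal. Join crosscaps $i$ and $j$ by two disjoint arcs to form a two-sided curve $\gamma$ that passes once through each. Then $z_-(\gamma^+)=\pm(c_i-c_j)$. The class of $\gamma$ is $\pm(e_i+e_j)$ if no crosscap lies between the arcs, and $\pm(e_i+e_j+2e_k)$ if only crosscap $k$ does. If $\zeta$ vanishes on all these classes, then $\{i,j\}$ is exactly the set of indices $k$ with $\zeta(e_k)\ne0$. This happens for at most one pair $\{i,j\}$, whereas at least three pairs have $c_i\ne c_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:system}(d)]
Suppose that $\psi$ is a balanced epimorphism lifting $\pm x$. Its restriction to $\pi_1(\wh\Sigma)$ is a nonzero functional $y$ on $H_1(\wh\Sigma;\F_7)$ with $y\circ t=\omega y$, for a primitive cube root of unity $\omega$. We use the notation of \S\ref{sec:seven} for this $\omega$; Lemma~\ref{lem:twists} and \eqref{eq:split} hold for both choices. Then $y$ factors through the projection to $U$. Up to a scalar, $\psi\circ\phi$ restricts to $y'=y\circ\hat\phi$. By \eqref{eq:field}, $\hat\phi$ has no eigenvalue on $U$, so $y$ and $y'$ are linearly independent. Both vanish on $\wh L$. By \eqref{eq:split} they are therefore independent on $U_P$.

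For $v\in U_P$ put $\delta(v)=\Phi(y(v))-\Phi(y'(v))$. This is positive if only $y'(v)$ vanishes, negative if only $y(v)$ vanishes, and zero otherwise. For liftable $\gamma$ we have $\Delta_\gamma(\psi)=\delta([\gamma^+])-\delta([\gamma^-])$. Applying this to the images of $\gamma_0$ under $\Gamma$, we get
\begin{equation}\label{eq:delta}
\delta(g[\gamma_0^+])=\delta(g[\gamma_0^-])\qquad\text{for all }g\in\cE .
\end{equation}
Let $Z$ be an $\cE$-translate of the $4$-dimensional space $U_0+\langle[\gamma_0^+],[\gamma_0^-]\rangle$. One factor $SL_2(\F_7)$ of $\Omega$ preserves $Z/U_0$ and acts doubly transitively on its lines. By Lemma~\ref{lem:twists}(a) and (b), any two vectors of $Z$ that are independent modulo $U_0$ are therefore multiples of $g[\gamma_0^+]$ and $g[\gamma_0^-]$ for some $g\in\cE$. So \eqref{eq:delta} shows that $\delta$ is constant on $Z\setminus U_0$. Each of $y$ and $y'$ has a zero in this set, so the constant is $0$.

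These spaces $Z$ cover the isotropic vectors of $U_P$, because $\Omega$ is transitive on the nonzero isotropic vectors of $\overline U$. Hence $y$ and $y'$ have the same zeros among the isotropic vectors in $U_P\setminus U_0$. The image of $\ker(y|_{U_P})$ in $\overline U$ has dimension at least $3$. It is spanned by isotropic vectors, since a plane section of a split quadric surface is a smooth conic or a pair of lines. So $\ker(y|_{U_P})$ is spanned by isotropic vectors outside $U_0$, and $y'$ vanishes on it. This contradicts the independence of $y$ and $y'$ on $U_P$.
\end{proof}

\section{Smooth versus ribbon M\"obius bands}\label{sec:gap}

Fix $m$ and $x$ as in Proposition~\ref{prop:system}. High powers of Dehn twists leave the homomorphisms to $Q$ unchanged, but give the unbalanced ones large signature defects.

\begin{proposition}\label{prop:large}
For every $h\ge1$ and $\kappa>0$ there are admissible systems $m^1,\dots,m^h$ such that the manifolds $Y_j=Y_{m^j}$ have the following properties.
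\begin{enumerate}
\item As subsets of $\Hom(\pi_1(\Sigma),Q)$, the sets $\Hom(\pi_1(Y_j),Q)$ and $\Hom(\pi_1(Y_m),Q)$ coincide. In particular, Proposition~\ref{prop:system} holds for each $Y_j$, with the same $x$.
\item Put $Y=Y_1\#\cdots\#Y_h$. If $\psi\colon\pi_1(Y)\to Q$ satisfies $|\rho(Y,\psi)|\le\kappa$, then its restriction $\psi_j$ to each $\pi_1(Y_j)$ is balanced.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\Hom(\pi_1(\Sigma),Q)$ is finite. So there are two-sided simple closed curves $\gamma_1,\dots,\gamma_r\subset P$ such that every unbalanced homomorphism has some $\Delta_{\gamma_i}\ne0$. Let $n_{ij}$ be positive multiples of $21$, and put
\[
m^j=T_{\gamma_1}^{n_{1j}}\cdots T_{\gamma_r}^{n_{rj}}(m).
\]
These systems are admissible. The $n$th power of a Dehn twist changes a loop by inserting $n$th powers of loops, and $Q$ has exponent $21$. So the lifted twists fix every homomorphism $\pi_1(\Sigma)\to Q$. Such a homomorphism therefore extends over the handlebody of $m^j$ exactly when it extends over that of $m$. This proves (a).

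The handlebody of $m^j$ is obtained from $N$ by cutting along $r$ parallel copies of $\Sigma$ and regluing by the lifted twists. Equivalently, we perform Dehn surgery on copies of $\gamma_i^+$ and $\gamma_i^-$ in the $i$th surface. The coefficients are $\pm1/n_{ij}$ in the surface framing, with opposite signs for the two curves. In \eqref{eq:heegaard} this is done in both handlebodies, and the second has the opposite orientation and is attached by $\phi$. So $Y_j$ is obtained from $Y_m$ by surgery on $4r$ curves. For each $i$, the curves are homotopic to $\gamma_i^+,\gamma_i^-,\phi\gamma_i^+,\phi\gamma_i^-$ and carry the signs $+,-,-,+$, up to one overall sign. The homomorphisms identified in (a) agree on the exterior of these curves. Lemma~\ref{lem:surgery} and \eqref{eq:slope} give
\[
\rho(Y,\psi)=\pm\sum_{i,j}n_{ij}\,\Delta_{\gamma_i}(\psi_j)+O(1),
\]
where the error is bounded independently of $\psi$ and of the $n_{ij}$.

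If some $\psi_j$ is unbalanced, the sum is a nonzero linear form in the $n_{ij}$, and only finitely many forms occur. Choose a vector of positive integers at which none of them vanishes, and multiply it by a sufficiently large multiple of $21$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:mobius}]
Apply Proposition~\ref{prop:large} with $h=1$ and $\kappa\ge9$, and let $K=K_{m^1}$. By Proposition~\ref{prop:ball}, $K$ bounds a smooth M\"obius band in $B^4$. Suppose that it also bounds a homotopy-ribbon one. By Lemma~\ref{lem:cover}, $Y_1$ has a homotopy-ribbon filling $X$ with $b_2(X)=1$. By Proposition~\ref{prop:defect}, every homomorphism $\pi_1(X)\to Q$ restricts on $Y_1$ to one with $|\rho|\le9$, which is therefore balanced.

Since $\dim H^1(Y_1;\F_3)=3$, Proposition~\ref{prop:ranks}(a) gives a nonzero class in $H^1(X;\F_3)$. Its restriction is nonzero and balanced, so it is $\pm x$ by Proposition~\ref{prop:system}(c). Thus $x$ extends over $X$. Since $\dim H^1(Y_1;\cL_x)\ge3$, Proposition~\ref{prop:ranks}(b) shows that one of the groups $H^1(X;\cL_{\pm x})$ is nonzero. So there is an epimorphism $\pi_1(X)\to Q$ lifting $x$ or $-x$. Its restriction to $\pi_1(Y_1)$ is a balanced epimorphism, contrary to Proposition~\ref{prop:system}(d).

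Finally, $H^1(Y_1;\F_3)$ contains classes that are not multiples of $x$, and their defects exceed $\kappa$ in absolute value. As $\kappa$ grows, we obtain infinitely many different double branched covers, and hence infinitely many knots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:linear}]
Apply Proposition~\ref{prop:large} with $\kappa=11h$, and let $K=K_{m^1}\#\cdots\#K_{m^h}$. Then $\gfour(K)\le h$. Suppose that $Y$ has a homotopy-ribbon filling $X$ with $b=b_2(X)<9h/7$. Since $2b+7h\le\kappa$, every homomorphism $\pi_1(X)\to Q$ is balanced on each $Y_j$.

Let $d=\dim H^1(X;\F_3)$. Proposition~\ref{prop:ranks}(a) gives $2d\ge3h-b>0$. By Proposition~\ref{prop:system}(c), $H^1(X;\F_3)$ embeds in the sum of the $h$ lines $\langle x\rangle\subset H^1(Y_j;\F_3)$. It projects isomorphically onto the sum of some $d$ of these lines. So there is a class $\xi\in H^1(X;\F_3)$ that restricts to $\pm x$ on $k\ge d$ of the summands $Y_j$ and to zero on the others.

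Let $e$ be the sum of $\dim H^1(Y_j;\F_7)$ over those other summands. Then $e\le3(h-k)$ by Lemma~\ref{lem:branched}(c). A cocycle on a free product is a collection of cocycles on its factors. So the restriction
\[
H^1(Y;\cL_{\pm\xi})\longrightarrow\bigoplus_jH^1(Y_j;\cL_{\pm\xi})
\]
is onto, and its kernel has dimension $k-1$. By Proposition~\ref{prop:system}(b), $\dim H^1(Y;\cL_\xi)\ge3k+e+k-1$. By Proposition~\ref{prop:system}(d), the classes that come from $X$ vanish on the $k$ summands where $\xi\ne0$, so $\dim H^1(X;\cL_{\pm\xi})\le e+k-1$. Proposition~\ref{prop:ranks}(b) now gives
\[
4k+e-1\le b+1+2(e+k-1).
\]
Hence $b\ge2k-e\ge5k-3h\ge\frac52(3h-b)-3h$, that is, $7b\ge9h$. This is a contradiction, and the theorem follows from Lemma~\ref{lem:cover}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:bands}]
Ribbon knots bound homotopy-ribbon discs. So do knots with Alexander polynomial one, which bound locally flat discs whose complements have fundamental group $\Z$ \cite[Thm.~11.7B]{FQ}. A band move from $K$ to another knot gives a cobordism whose exterior is obtained from a collar of the exterior of $K$ by attaching a $2$-handle \cite[\S6.2]{GS}. By van Kampen's theorem, capping this cobordism with a homotopy-ribbon disc would give a homotopy-ribbon M\"obius band for $K$. This proves the first assertion.

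For the second, isotope a smooth M\"obius band $F$ for $K$ so that, as the radius increases, the minima come first, then the saddles as disjoint bands at a single level, and then the maxima. Just above the saddles, the cross-section is the split union of $K$ and an unlink. Since $F$ is connected, some of the bands join the components of this link along a tree. Move these bands to a slightly higher level than the others. The cross-section between the two levels is a knot $K'$. The part of $F$ above $K'$ is a concordance to $K$, and the part below is a ribbon M\"obius band.
\end{proof}

\begin{remark}\label{rem:disc}
The obstruction does not apply to the filling $W$ itself, because $\pi_1(W)$ has the quotient $\langle\phi\rangle$, in which the image of $\pi_1(\partial W)$ dies. The class $x$ does not extend over $W$, by \eqref{eq:notpullback}. It extends only with values in the group $\langle\hat\phi\rangle\cong\Z/9$.

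If $A$ had two crosscaps instead of three, then $F_0$ and $F$ would be discs. Our argument gives nothing in that case. Lemma~\ref{lem:branched}(a), which lets twists in $P$ detect all the relevant homology of $N$, depends on $F_0$ being one-sided.
\end{remark}

\end{document}
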